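# The Lavrentiev phenomenon for convex integrands of the gradient alone

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $\int_\Omega f(\nabla u)\,dx$, with $f$ convex and finite, can have a strictly smaller infimum over Sobolev maps than over Lipschitz maps with the same smooth boundary values. This already happens for maps from a smooth domain of $\mathbb R^3$ to $\mathbb R^2$, the lowest possible dimensions. It answers a question of Koch, Ruf and Schäffner. We also prove that $\frac1p-\frac1q\le\frac1{d-1}$ is the exact condition under which $(p,q)$-growth excludes the phenomenon on all Lipschitz domains and in all target dimensions. This includes the endpoint $p=d-1$, $q=\infty$.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$ be a bounded Lipschitz domain, let $f:\mathbb R^{m\times d}\to[0,\infty)$ be convex, and let $g:\mathbb R^d\to\mathbb R^m$ be locally Lipschitz. Put
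$$F(u)=\int_\Omega f(\nabla u)\,dx,\qquad I_p=\inf\{F(u):u\in g+W^{1,p}_0(\Omega;\mathbb R^m)\}.$$
Let $I_\infty$ be the infimum over Lipschitz maps equal to $g$ on $\partial\Omega$. Then $I_p$ is nondecreasing in $p$. The *Lavrentiev phenomenon* occurs if $I_1<I_\infty$. We say that $f$ has *$(p,q)$-growth* if
$$c|\xi|^p-C\le f(\xi)\le C(1+|\xi|^q)$$
for some $c,C>0$. The value $q=\infty$ means that no upper bound is imposed.

### Previous results

The phenomenon is known for convex integrands that depend on $x$ [10, 6, 2] and for nonconvex integrands of nonlinear elasticity [7]. For convex $f(\nabla u)$, the known results all go the other way.

- If $m=1$, it never occurs. See Bousquet–Mariconda–Treu [4] and Bousquet [3].
- For $m>1$, mollification and Jensen's inequality exclude it in the interior and on domains that are star-shaped with respect to a ball.
- On general Lipschitz domains, the best result is due to Koch, Ruf and Schäffner [9, Theorem 2.2 and Corollary 2.4], following Koch [8]. Under $(p,q)$-growth they prove $I_1=I_\infty$ in each of these cases:
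  - $p<d-1$ and $\frac1p-\frac1q\le\frac1{d-1}$;
  - $p=d-1$ and $q<\infty$;
  - $p>d-1$, or $d=2$.

On the general vectorial case they write: "While it is possible that even under the presence of sufficiently smooth boundary conditions, the Lavrentiev phenomenon/gap cannot occur, this seems non-trivial to show and the situation is unclear." To my knowledge, no counterexample was known.

### New results

**Theorem 1.** Let $d\ge3$, $m\ge2$ and $2<q<\infty$. There are a bounded $C^\infty$ domain $\Omega$ diffeomorphic to a ball, a datum $g\in C^\infty$, and a real-analytic convex $f$ with
$$c|\xi|\log(e+|\xi|)\le f(\xi)\le C(1+|\xi|^q),$$
such that $I_1<I_q$.

The next two theorems use integrands of the form
$$f(\xi)=|\xi|^p+\operatorname{dist}(\xi,K)^q,\qquad K\subset\mathbb R^{m\times d}\text{ a closed convex cone.}\tag{1}$$

**Theorem 2.** Let $d\ge3$, $m\ge d+3$ and $1\le p<q<\infty$ with $\frac1p-\frac1q>\frac1{d-1}$. There are a bounded Lipschitz domain, a datum $g\in C^\infty$ and an integrand (1) such that $I_p<I_q$.

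**Theorem 3.** Let $1\le p<\frac{d-2}2$, $d-2<q<\infty$ and $m=2d-3$. There are a bounded $C^\infty$ domain diffeomorphic to a ball, a datum $g\in C^\infty$ and an integrand (1), with $K$ a *linear subspace*, such that $I_p<I_q$.

For $(d,p,q)=(7,2,6)$, the integrand in Theorem 3 is an even, uniformly convex polynomial.

**Theorem 4.** Let $d\ge2$ and let $\Omega,f,g$ be as in the first paragraph, with no growth assumption. For every $v\in W^{1,d-1}_0(\Omega;\mathbb R^m)$ there are $v_k\in C_c^\infty(\Omega;\mathbb R^m)$ with $v_k\to v$ in $W^{1,d-1}$ and $F(g+v_k)\to F(g+v)$.

For example, in dimension three the bound $f(\xi)\ge|\xi|^2$ alone excludes the phenomenon.

**Corollary.** Let $d\ge3$, $m\ge d+3$, $1\le p<\infty$ and $p\le q\le\infty$. Then $I_1=I_\infty$ holds for all bounded Lipschitz domains, all smooth data and all convex $f$ with $(p,q)$-growth if and only if
$$\frac1p-\frac1q\le\frac1{d-1}.$$

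*Proof.* Maps of finite energy lie in $g+W_0^{1,p}$. Sufficiency follows from [9] if $p<d-1$, and from Theorem 4 if $p\ge d-1$. Necessity is Theorem 2, applied with a large finite exponent if $q=\infty$. ∎

### Method

Our method has points in common with the work of Braides and Nodargi on masonry [5]. Their energy grows linearly on a convex cone of strains and quadratically in other directions. They control it by testing the unilateral constraint against a constant stress in the polar cone and integrating by parts [5, §5]. They pass between smooth and rough maps using convexity, translation invariance and Jensen's inequality [5, §6.4].

The integrands (1) have a similar mixed growth. We test against a singular divergence-free field $\sigma$, as in Zhikov's duality argument [10].

When the integrand may depend on $x$, the stress $\sigma(x)$ need only be compatible with the singular gradient $\nabla u(x)$ at the same point. Here $\sigma(x^*)$ must be compatible with $\nabla u(x)$ for *all pairs* $x^*,x$. We achieve this on domains that twist around a segment of their boundary. In Theorems 1 and 2 the compatibility is a unilateral inequality. Theorem 4 uses the Jensen argument, together with cut-off functions adapted to the map, an idea taken from [9].

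## 2. Tools

Throughout, $q'=q/(q-1)$. Fix

- a smooth nondecreasing $h$ with $h=0$ on $(-\infty,\frac12]$ and $h=1$ on $[1,\infty)$;
- an even $\eta\in C_c^\infty(-0.2,0.2)$ with $\eta\ge0$ and $\int\eta=1$.

All other notation is local to each section.

We call $\sigma\in L^{q'}(\Omega;\mathbb R^{m\times d})$ *divergence-free* if $\int_\Omega\sigma:\nabla\varphi=0$ for all $\varphi\in C_c^\infty(\Omega;\mathbb R^m)$. By density, we then have
$$\int_\Omega\sigma:\nabla\tilde u=\int_\Omega\sigma:\nabla g\qquad\text{for all }\tilde u\in g+W_0^{1,q}.\tag{2}$$

**Lemma A.** Let $1\le p<q<\infty$ and let $f$ be given by (1). Let $\sigma\in L^{q'}$ be divergence-free, with $\sigma(x):\xi\le0$ for all $\xi\in K$ and a.e. $x$. Suppose that $u\in g+W^{1,p}_0$ satisfies
$$\|\sigma\|_{q'}\,\|\operatorname{dist}(\nabla u,K)\|_q<\int_\Omega\sigma:\nabla g=:c_0.$$
Then $I_p<I_q$ for the datum $Tg$, for all large $T$.

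*Proof.* We have $\sigma:\xi\le|\sigma|\operatorname{dist}(\xi,K)$ for every $\xi$. By (2) and Hölder's inequality, $I_q\ge T^q(c_0/\|\sigma\|_{q'})^q$. On the other hand,
$$I_p\le F(Tu)=T^p\|\nabla u\|_p^p+T^q\|\operatorname{dist}(\nabla u,K)\|_q^q,$$
which is smaller for large $T$. ∎

**Lemma B.** Let $S$ be a proper linear subspace of $\mathbb R^d$ and $\varrho=\operatorname{dist}(\cdot,S)$. Let $z$ be locally Lipschitz on $\Omega\setminus S$. Assume that $\{z\ne0,\ \varrho\ge\varepsilon\}\Subset\Omega$ for each $\varepsilon>0$, and that $|\nabla z|+|z|/\varrho\in L^p(\Omega)$. Then $z\in W_0^{1,p}(\Omega)$.

*Proof.* The functions $h(\varrho/\varepsilon)z$ are Lipschitz with compact support and tend to $z$ in $L^p$. Their gradients differ from $\nabla z$ by at most $C(|\nabla z|+|z|/\varrho)\mathbf 1_{\{\varrho<\varepsilon\}}$. ∎

**Smooth domains.** Let $D$ be the image of the half-space $\{x_1>0\}$ under a diffeomorphism of $\mathbb R^d$, and let $E$ be bounded. Then there is a bounded $C^\infty$ domain $\Omega$, diffeomorphic to a ball, with
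$$D\cap E\subset\Omega\subset D.\tag{3}$$
Indeed, take the image of the smooth bounded convex set $\{x_1>\Theta(|x|)\}$. Here $\Theta$ is smooth, convex, nondecreasing and superlinear, and vanishes on a long interval $[0,R]$.

## 3. Proof of Theorem 1

We first take $d=3$ and $m=2$. Write $x=(s,y)\in\mathbb R\times\mathbb R^2$ and $\omega(\theta)=(\cos\theta,\sin\theta)$. Let
$$D=\{(s,y):y\cdot\omega(s)>0\},$$
a twisted half-space. Each point of $D$ is uniquely $(s,r\omega(\phi))$ with $r>0$ and $|\phi-s|<\pi/2$. The real-valued angle $\phi$ is smooth on $D$ and is locally a function of $y$ alone. Choose $\Omega$ by (3) with $E=\{|s|\le3,\ r\le1\}$.

### Step 1. A unilateral inequality

Choose smooth functions $\chi,Z$ on $[0,\infty)$ as follows:

- $\chi$ is nonincreasing, equals $1$ on $[0,1]$, and vanishes on $[1.2,\infty)$;
- $Z=1-\chi$ on $[0,3.4]$, $Z$ is nonincreasing on $[3.4,3.6]$, and $Z$ vanishes on $[3.6,\infty)$.

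For $\phi\ge0$ put
$$V(s,\phi)=\eta(s)\chi(\phi)+8\eta(s-2.3)Z(\phi),\qquad W(s,\phi)=2\chi'(\phi)\int_{s-2.3}^s\eta .$$
Extend these by $V(-s,-\phi)=V(s,\phi)$ and $W(-s,-\phi)=-W(s,\phi)$. For $|\phi|\le1$ we have $V=\eta(s)$ and $W=0$, so both functions are smooth. They are supported in $\{|s|\le2.5,\ |\phi-s|\le1.5\}$, and $1.5<\pi/2$.

We claim that
$$\sin(\theta-\phi)\,\partial_\phi V+\Lambda\,\partial_sW\le0\qquad\text{if }|\theta|\le0.2\text{ and }\tfrac12\le\Lambda\le2.\tag{4}$$
The left side is invariant under $(s,\phi,\theta)\mapsto(-s,-\phi,-\theta)$, so assume $\phi\ge0$.

For $\phi\in[1,1.2]$, the number $S=\sin(\phi-\theta)$ lies in $[\frac12,1]$. The left side equals
$$|\chi'(\phi)|\,\big[(S-2\Lambda)\eta(s)+(2\Lambda-8S)\eta(s-2.3)\big]\le0.$$
For $\phi\in[3.4,3.6]$ we have $W=0$ and $\partial_\phi V\le0$. Also $\sin(\theta-\phi)>0$, because $\phi-\theta\in(\pi,2\pi)$. For all other $\phi\ge0$ the left side vanishes. This proves (4).

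### Step 2. The singular map and the datum

Let $L\ge1$, to be chosen later. Set
$$\lambda(r)=\max\{L,\log(1/r)\}^3,\qquad u=\Big(V(s,\phi),\ \frac{W(s,\phi)}{r\lambda(r)}\Big),\qquad g=h(r)u.$$
Extended by zero outside $D$, the map $g$ is $C^\infty$ on $\mathbb R^3$, since $\lambda$ is constant for $r\ge 1/e$. In $\Omega$,
$$|\nabla u|+\frac{|u|}r\le \frac Cr+\frac C{r^2\lambda(r)}.$$
By Lemma B, $u\in g+W_0^{1,1}$. The same bound shows that $\Phi(\nabla u)\in L^1(\Omega)$, where $\Phi(\xi)=|\xi|\log(e+|\xi|)$.

### Step 3. The stress

For $t>0$ and $|\theta|\le0.2$, define the matrix $\Sigma(t,\theta)$ by
$$\Sigma(t,\theta):\nabla(v,w)=\frac1t\big(\omega(\theta)\cdot\nabla_yv+\lambda(t)\,\partial_sw\big).$$
Put $\sigma=\mathbf 1_{\{|\phi|<0.2\}}\Sigma(r,\phi)$ in $\Omega$.

The first row of $\sigma$ is a bounded function of $\phi$ times $y/|y|^2$. It is therefore the rotated $y$-gradient of a Lipschitz function of $\phi$. The second row points in the $s$-direction and is locally independent of $s$. Hence $\sigma$ is divergence-free in $\Omega$. It lies in $L^{q'}$, because $|\sigma|\le2\lambda(r)/r$ and $q'<2$.

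Where $|\phi|<0.2$ we have $g=(\eta(s)h(r),0)$. Thus
$$\int_\Omega\sigma:\nabla g=\int_{-0.2}^{0.2}\!\iint\eta(s)h'(r)\,ds\,dr\,d\phi=0.4.\tag{5}$$

### Step 4. The integrand and the lower bound

Let $\kappa=2^{-1/3}$. Fix $\mu$ with $\max\{q',1+\kappa\}<\mu<2$, and then $\varepsilon>0$ with $\varepsilon\int_\Omega r^{-\mu}\le0.1$. These choices do not depend on $L$. Define
$$f_0(\xi)=\sup_{t>0,\ |\theta|\le0.2}\big(\Sigma(t,\theta):\xi-\varepsilon t^{-\mu}\big).$$
This function is convex. Letting $t\to\infty$ shows that it is nonnegative. Moreover $\Sigma:\xi\le|\xi|^q+|\Sigma|^{q'}$, and $|\Sigma(t,\theta)|^{q'}-\varepsilon t^{-\mu}$ is bounded above since $\mu>q'$. So $f_0(\xi)\le|\xi|^q+C_L$.

In $\Omega$ we have $f_0(\xi)\ge\sigma(x):\xi-\varepsilon r^{-\mu}$. By (2) and (5),
$$\int_\Omega f_0(\nabla\tilde u)\ge0.3\qquad\text{for all }\tilde u\in g+W_0^{1,q}.\tag{6}$$

### Step 5. The energy of $u$

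With $\Lambda=\lambda(t)/\lambda(r)$,
$$\Sigma(t,\theta):\nabla u=\frac{\sin(\theta-\phi)\,\partial_\phi V+\Lambda\,\partial_sW}{tr}\le\frac{C(1+\Lambda)}{tr},\tag{7}$$
where $C$ is independent of $L$. There are three cases.

- If $\frac12\le\Lambda\le2$, the left side of (7) is nonpositive by (4).
- If $\Lambda>2$, then $t<e^{-L}$ and $1/r<t^{-\kappa}$. The left side is at most $Ct^{-1-\kappa}\log^3(1/t)$. For large $L$ this is at most $\varepsilon t^{-\mu}$.
- If $\Lambda<\frac12$, then $r<e^{-L}$ and $1/t<r^{-\kappa}$. The left side is at most $Cr^{-1-\kappa}$.

Hence, for large $L$,
$$f_0(\nabla u)\le Cr^{-1-\kappa}\,\mathbf 1_{\{r<e^{-L}\}}.$$
Since $1+\kappa<2$, we can fix $L$ so that $\int_\Omega f_0(\nabla u)\le0.1$. Choose $\delta>0$ with $\delta\int_\Omega\Phi(\nabla u)\le0.1$, and put $f=f_0+\delta\Phi$. By (6),
$$I_1\le0.2<0.3\le I_q.$$

### Step 6. Other dimensions and analyticity

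If $d>3$, add variables $\bar x\in\mathbb R^{d-3}$. Multiply $u$ and $g$ by a function $\zeta(\bar x)\in C_c^\infty$ with $0\le\zeta\le1$ and $\int\zeta=1$. Apply (3) to $D\times\mathbb R^{d-3}$ and $E\times\operatorname{supp}\zeta$. Since $\Sigma$ involves no $\bar x$-derivatives, (7) is simply multiplied by $\zeta$, and the proof is unchanged.

If $m>2$, give the extra components zero boundary values and add $\Phi$ of their gradient to $f$.

Finally, every convex function on $\mathbb R^N$ is a uniform limit of real-analytic convex functions (Azagra [1]). Replace $f$ by such a function lying between $f$ and $f+0.05/|\Omega|$. The gap and the growth bounds persist. ∎

## 4. Proof of Theorem 2

It suffices to treat $m=d+3$. Further components can be left unconstrained by $K$ and given zero boundary values.

Let $n=d-1$. The hypothesis says $n/q<n/p-1$. Choose $\alpha$, and then $\mu$, with
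$$\frac nq<\alpha<\min\Big\{\frac np-1,\ 1+\frac{n-1}q\Big\},\qquad \nu:=n-\alpha<\mu<\frac n{q'}.$$
Then $\nu>0$ and
$$(\alpha+1)p<n,\qquad\alpha p<n-1,\qquad(\alpha-1)q<n-1,\qquad\mu q'<n.\tag{8}$$
Put $A=e^{4\mu}$ and $L=8\mu/(\mu-\nu)>8$.

Write $x=(s,y)$ with $y=(a,b,\bar y)\in\mathbb R\times\mathbb R\times\mathbb R^{n-2}$. Define
$$\Omega=\{-1<s<L+1,\quad 0<b<2,\quad e^{s-1}b<a<e^{s+1}b,\quad|\bar y|<b\}.$$
This is the image of a bounded convex open set under the diffeomorphism $(s,a,b,\bar y)\mapsto(s,e^sa,b,\bar y)$. Diffeomorphisms preserve the uniform cone property, so $\Omega$ is Lipschitz. In $\Omega$, the quantities $a$, $b$ and $|y|$ are comparable.

Our maps have the form $(U_1,U_2,z_0,z_L)$, where

- $U_1$ is a vector field with components only in the directions $s,a$;
- $U_2$ is a vector field with components only in the directions $s,b,\bar y$;
- $z_0$ and $z_L$ are scalars.

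This makes $2+(d-1)+2=d+3$ components.

### Step 1. The stress and the cone

For $j\in\{0,L\}$, let
$$k_j=(e^j,1,0)\in\mathbb R^n,\qquad\pi_j=\mathbf 1_{\{|s-j|>2\}}\,|a-e^jb|^{-\mu}.$$
At points of $\Omega$ with $|s-j|>2$ we have $|\log(a/b)-j|>1$. So $\pi_j$ is comparable to $b^{-\mu}$ there. Define $\sigma$ by
$$\sigma:\nabla(U_1,U_2,z_0,z_L)=b^{-\mu}\operatorname{div}U_1+a^{-\mu}\operatorname{div}U_2+\sum_{j\in\{0,L\}}\pi_j\,k_j\cdot\nabla_yz_j.\tag{9}$$
Each coefficient is constant in the directions of the derivatives it multiplies. Hence $\sigma$ is divergence-free. Also $|\sigma|\le C|y|^{-\mu}\in L^{q'}$ by (8). Let
$$K=\{\xi:\ \sigma(x^*):\xi\le0\text{ for all }x^*\in\Omega\}.$$

### Step 2. The singular map

Let $M\in C^\infty(\mathbb R^n\setminus\{0\})$ be nonnegative, not identically zero, and homogeneous of degree $-\alpha$, with support in
$$\{b>0,\quad e^{1/2}b\le a\le e^{3/4}b,\quad|\bar y|\le b/2\}.$$
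Put
$$\psi(s,y)=M(e^{-s}a,b,\bar y),\qquad N(s)=\int_{s-L}^s\eta .$$
In the coordinates $(s,a,b,\bar y)$, let $X_1=(1,a,0,0)$ and $X_2=(1,0,-b,-\bar y)$. Then
$$X_1\cdot\nabla\psi=0,\quad X_2\cdot\nabla\psi=\alpha\psi,\quad\operatorname{div}X_1=1,\quad\operatorname{div}X_2=1-n.$$
The second identity is Euler's relation, since $X_2=X_1-(0,y)$. Define
$$U_1=e^{-s}N\psi X_1,\qquad U_2=-Ae^{(\nu-1)s}N\psi X_2,$$
$$z_j=-B\,\eta(s-j)\int_0^\infty\psi(s,y-tk_j)\,dt,$$
with $B>0$ chosen below. Direct differentiation gives
$$\operatorname{div}U_1=e^{-s}N'\psi,\quad\operatorname{div}U_2=-Ae^{(\nu-1)s}N'\psi,\quad k_j\cdot\nabla_yz_j=-B\eta(s-j)\psi.\tag{10}$$

Let $\varrho_j=\operatorname{dist}(y,\mathbb Rk_j)$. For $|s-j|\le0.2$, the support of $\psi(s,\cdot)$ stays at a fixed positive angle from the line $\mathbb Rk_j$. On the support of the integrand defining $z_j$, we therefore have $\varrho_j\le|y-tk_j|\le C\varrho_j$. Hence $z_j$ is smooth where $\varrho_j>0$, and in $\Omega$
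$$|\nabla z_j|+\frac{|z_j|}{\varrho_j}\le C\varrho_j^{-\alpha},\qquad|\nabla U_i|+\frac{|U_i|}{|y|}\le C|y|^{-\alpha-1}.\tag{11}$$
The sets $\{\varrho_j=0\}$ and $\{y=0\}$ have codimensions $n-1$ and $n$. By (8), both right-hand sides in (11) lie in $L^p$.

The map $u^0=(U_1,U_2,z_0,z_L)$ is supported in
$$\{-0.2\le s\le L+0.2,\quad e^{s-0.2}b\le a\le e^{s+3/4}b,\quad|\bar y|\le b/2\}.$$
Indeed, the $s$-section of this set is a convex cone. It contains the support of $\psi(s,\cdot)$, and it contains $k_j$ when $|s-j|\le0.2$. Lemma B, applied to each component, now gives
$$(1-h(b))\,u^0\in W_0^{1,p}(\Omega).\tag{12}$$

### Step 3. $\nabla u^0\in K$ almost everywhere

Let $x^*=(s^*,a^*,b^*,\bar y^*)\in\Omega$ and $\tau=\log(a^*/b^*)$, so that $|\tau-s^*|<1$. By (9) and (10), $\sigma(x^*):\nabla u^0(x)$ equals $\psi(x)$ times
$$(b^*)^{-\mu}e^{-s}\big(\eta(s)-\eta(s-L)\big)\big(1-Ae^{\nu s-\mu\tau}\big)-B\sum_j\pi_j(x^*)\eta(s-j).\tag{13}$$
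This vanishes unless $|s-j|\le0.2$ for $j=0$ or $j=L$. Fix that $j$.

- Suppose $j=0$ and $|s^*|\le2$. Then $\tau\le3$, so $Ae^{\nu s-\mu\tau}\ge e^{4\mu-\nu-3\mu}\ge1$. The first term of (13) is nonpositive.
- Suppose $j=L$ and $|s^*-L|\le2$. Then $\tau\ge L-3$, so $Ae^{\nu s-\mu\tau}\le e^{8\mu-(\mu-\nu)L}=1$. The first term is again nonpositive.
- Suppose $|s^*-j|>2$. Then (13) is at most $(C-cB)(b^*)^{-\mu}\eta(s-j)$, with $c,C>0$ independent of $B$.

Choosing $B\ge C/c$ makes (13) nonpositive in all cases.

### Step 4. The datum

Set
$$g_\varepsilon=h(b)\big(U_1,\ U_2,\ h(\varrho_0/\varepsilon)z_0,\ h(\varrho_L/\varepsilon)z_L\big),\qquad u_\varepsilon=g_\varepsilon+(1-h(b))u^0.$$
Then $g_\varepsilon\in C^\infty(\mathbb R^d)$, and $u_\varepsilon\in g_\varepsilon+W_0^{1,p}$ by (12). Moreover
$$u^0-u_\varepsilon=(0,0,E_0,E_L),\qquad E_j=h(b)\big(1-h(\varrho_j/\varepsilon)\big)z_j.$$

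Membership in $K$ depends on the row $\nabla z_j$ only through $k_j\cdot\nabla_yz_j$. Also $k_j\cdot\nabla_y\varrho_j=0$, and $\psi$ is bounded on $\Omega\cap\{b\ge\frac12\}$. By Step 3, (10) and (11),
$$\operatorname{dist}(\nabla u_\varepsilon,K)\le\sum_j|k_j\cdot\nabla_yE_j|\le C\sum_j(1+\varrho_j^{1-\alpha})\mathbf 1_{\{\varrho_j<\varepsilon\}}.$$
This tends to $0$ in $L^q$ as $\varepsilon\to0$, because $(\alpha-1)q<n-1$.

Finally, $\pi_j$ vanishes near the support of $z_j$. So the divergence theorem gives
$$\int_\Omega\sigma:\nabla g_\varepsilon=\int_\Omega\operatorname{div}\Big(h(b)\big(b^{-\mu}U_1+a^{-\mu}U_2\big)\Big)=2A\int_{\partial\Omega\cap\{b=2\}}a^{-\mu}e^{(\nu-1)s}N\psi .$$
This number is positive and independent of $\varepsilon$. Lemma A therefore applies for small $\varepsilon$. ∎

## 5. Proof of Theorem 3

Let $n=d-2$, so that $2p<n<q$. Write $x=(t,s,y)\in\mathbb R\times\mathbb R\times\mathbb R^n$ and $u=(w,v,z)\in\mathbb R\times\mathbb R^n\times\mathbb R^n$. Let $K$ be the kernel of the linear map
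$$\mathcal A(\nabla u)=(\partial_tv+\partial_sz,\ \ \partial_sv-\nabla_yw).$$

**The domain.** Choose a smooth path $Q:\mathbb R\to SO(n)$ such that $\nu(s)=Q(s)e_1$ visits all the vectors $\pm e_i$ for $|s|<1$. The hemispheres $\{\omega\cdot\nu(s)>0\}$, $|s|<1$, then cover $S^{n-1}$. A partition of unity gives a smooth function $\gamma(s,\omega)$, compactly supported in $\{|s|<1,\ \omega\cdot\nu(s)>0\}$, with
$$\int\gamma(s,\omega)\,ds=1\qquad\text{for every }\omega\in S^{n-1}.$$
Extend $\gamma$ to be $0$-homogeneous in $y$, and put $\Gamma(s,y)=\int_{-\infty}^s\gamma(s',y)\,ds'$.

Let $\beta(t)=2h(|t|/2)$ and $D=\{y\cdot\nu(s)+\beta(t)>0\}$. This is the image of a half-space under $(t,s,y)\mapsto(t,s,Q(s)(y-\beta(t)e_1))$. Choose $\Omega$ by (3) with $E=\{|t|\le4,\ |s|\le1,\ |y|\le1\}$.

**The singular map.** Let $\zeta(t)=1-h(|t|/4)$ and
$$u=(\zeta\,\partial_s\gamma,\ \ \zeta\,\nabla_y\gamma,\ \ -\zeta'\,\nabla_y\Gamma),\qquad g=h(|y|)u\in C^\infty(\mathbb R^d).$$
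Then $\mathcal A(\nabla u)=0$ for $y\ne0$.

The map $u$ vanishes for $|t|\ge4$. It also vanishes for $|s|\ge1$, where $\Gamma$ equals $0$ or $1$. For $|t|\le2$, it vanishes outside the support of $\gamma$. For $|t|\ge2$, all points with $|y|\le1$ lie in $D$. Thus $u-g$ satisfies the support condition of Lemma B with $S=\{y=0\}$. Since $|\nabla u|+|u|/|y|\le C|y|^{-2}\in L^p$, we get $u\in g+W_0^{1,p}$.

**The stress.** Define $\sigma$ by
$$\sigma:\nabla(w,v,z)=\frac y{|y|^n}\cdot\Big[s\,h'(t)(\partial_sv-\nabla_yw)-h(t)(\partial_tv+\partial_sz)\Big].$$
Its values are orthogonal to $K$, and $\sigma\in L^{q'}$ because $q>n$.

For a test map $(w,v,z)\in C_c^\infty(\Omega)$, the $z$-term integrates to zero. The two $v$-terms cancel after integration by parts in $s$ and $t$. The $w$-term gives
$$|S^{n-1}|\iint s\,h'(t)\,w(t,s,0)\,dt\,ds.$$
This is zero, since $h'$ is supported in $[\frac12,1]$ and $(t,s,0)\notin\Omega$ for $|t|\le1$. So $\sigma$ is divergence-free.

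Finally, $\mathcal A(\nabla g)=\big(0,\,-\zeta\,\partial_s\gamma\;h'(|y|)\,y/|y|\big)$. Using $\int s\,\partial_s\gamma\,ds=-1$, we obtain
$$\int_\Omega\sigma:\nabla g=-\int s\,\partial_s\gamma\;h'(t)\,h'(|y|)\,|y|^{1-n}\,dx=|S^{n-1}|>0.$$
Since $\operatorname{dist}(\nabla u,K)=0$, Lemma A applies. ∎

## 6. Proof of Theorem 4

Let $p=d-1$. Extend $v$ by zero and put $u=g+v$. By Fatou's lemma, it suffices to assume $F(u)<\infty$ and to find approximations with $\limsup F(g+v_k)\le F(u)$. Note that $f(\nabla u)\in L^1_{\rm loc}(\mathbb R^d)$.

**Local mollification.** Since $\Omega$ is Lipschitz, there are a finite open cover $(O_i)$ of $\overline\Omega$ and nonnegative mollifiers $\rho^i\in C_c^\infty(B_1)$ with the following property. For small $\delta$, the function
$$v_i^\delta=\rho^i_\delta*v$$
vanishes on $O_i$ outside a compact subset of $\Omega$. On a boundary patch, one takes $\rho^i$ supported in a small ball inside a cone of inward directions. Fix nonnegative $\varphi_i\in C_c^\infty(O_i)$ with $\sum_i\varphi_i=1$ near $\overline\Omega$.

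**The set where the mollifications disagree.** Since $p-d=-1$, Poincaré's inequality gives
$$|v_i^\delta(x)-v_1^\delta(x)|^p\le\frac C\delta\int_{B_\delta(x)}|\nabla v|^p.$$
Let $E_\delta=\{\max_i|v_i^\delta-v_1^\delta|>1\}$. Choose a maximal disjoint family of balls $B_\delta(x_k)$, $1\le k\le n_\delta$, with centres in $E_\delta$. The balls $B_{2\delta}(x_k)$ cover $E_\delta$, and
$$n_\delta\,\delta\le C\int_{\bigcup_kB_\delta(x_k)}|\nabla v|^p.$$
In particular $n_\delta\delta\le C$, so the union has measure at most $C\delta^{d-1}$. Absolute continuity of the integral then gives
$$n_\delta\,\delta\to0.\tag{14}$$

**A partition of unity with zero gradient on $E_\delta$.** For each coordinate $l$, choose a smooth $\theta_l:\mathbb R\to[0,1]$ that vanishes on the $l$-th projections of the balls $B_{2\delta}(x_k)$ and equals $1$ outside those of the balls $B_{3\delta}(x_k)$. Define
$$P_\delta(x)=\Big(\int_0^{x_l}\theta_l\Big)_{l=1}^d,\qquad\varphi_i^\delta=\varphi_i\circ P_\delta.$$
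The map $P_\delta$ is $1$-Lipschitz, and $\nabla P_\delta=0$ on $E_\delta$. By (14), $|P_\delta(x)-x|\le6\sqrt d\,n_\delta\delta\to0$ uniformly.

Hence, for small $\delta$, the $\varphi_i^\delta$ form a smooth partition of unity on $\overline\Omega$ subordinate to $(O_i)$. They converge uniformly to $\varphi_i$. Their gradients are uniformly bounded and vanish on $E_\delta$.

**Gluing.** Put $v^\delta=\sum_i\varphi_i^\delta v_i^\delta\in C_c^\infty(\Omega;\mathbb R^m)$. In $\Omega$,
$$\nabla g+\nabla v^\delta=\sum_i\varphi_i^\delta\,(\rho_\delta^i*\nabla u)+R_\delta,$$
where
$$R_\delta=\sum_i\varphi_i^\delta(\nabla g-\rho_\delta^i*\nabla g)+\sum_i(v_i^\delta-v_1^\delta)\otimes\nabla\varphi_i^\delta .$$
By construction, $R_\delta$ is bounded in $L^\infty$ and tends to $0$ in $L^p$. In particular $v^\delta\to v$ in $W^{1,p}$.

For $0<t<1$, convexity and Jensen's inequality give
$$f(\nabla g+t\nabla v^\delta)\le t\sum_i\varphi_i^\delta\,\big(\rho_\delta^i*f(\nabla u)\big)+(1-t)\,f\Big(\nabla g+\frac t{1-t}R_\delta\Big).$$
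The first term converges in $L^1(\Omega)$ to $tf(\nabla u)$. The second is bounded and converges in measure to $(1-t)f(\nabla g)$. Therefore
$$\limsup_{\delta\to0}F(g+tv^\delta)\le tF(u)+(1-t)F(g).$$
Letting $t\uparrow1$ and taking a diagonal sequence finishes the proof. ∎

## 7. Scope

The Corollary concerns Lipschitz domains and $m\ge d+3$. For $d=3$ and $p=1$, Theorem 1 shows that the threshold $q=2$ is already sharp for smooth domains and $m=2$. The paper does not determine the threshold for all exponents when one restricts to smooth domains, to even integrands, or to $2\le m<d+3$.
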